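# Sub-Gaussian estimation of the covariance structure of heavy-tailed distributions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** When one-dimensional marginals have bounded kurtosis, a covariance matrix can be estimated as accurately as if the data were Gaussian, but the known estimators with this property take exponential time. We construct a polynomial-time estimator under the same assumption. Let $\mathbf r$ be the effective rank, $m$ the sample size and $e^{-\beta}$ the order of the failure probability. For every covariance matrix, the principal components of the estimator and its low-rank approximation attain the sub-Gaussian rate $\sqrt{(\mathbf r+\beta)/m}$. The same rate holds in operator norm whenever the eigenvalues decay polynomially faster than $j^{-1/4}$, and more generally whenever some Schatten norm of order $p<4$ is comparable to the operator norm. These rates involve neither logarithmic factors nor the ambient dimension. The estimator is a sample covariance matrix from which a few observations have been deleted, and computing it requires only eigendecompositions.

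## 1. Introduction

For Gaussian data, the sample covariance matrix is easy to compute and is accurate with exponentially high probability. For heavy-tailed data it keeps the first property and loses the second. Minsker and Wei [14] sought an estimator that has both under moment assumptions alone, with principal component analysis (PCA) and low-rank estimation as the intended uses.

The statistical half of this problem has since been settled: Gaussian accuracy is attainable under a bound on the kurtosis. The known estimators that attain it optimize a non-convex criterion over all directions. For the mean of a random vector, this obstacle was removed by Hopkins [8]. For the covariance matrix it has remained, even when only the leading eigenvector is wanted.

We remove it for PCA and low-rank estimation with no restriction on the covariance matrix. We also remove it for estimation in operator norm, under a mild decay condition on the eigenvalues.

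The argument rests on an asymmetry. Deleting a few observations cannot make the sample covariance much too small, so any large error is an overestimate caused by a few points. A direction in which this happens may be hard to find, but any proposed direction can be checked and repaired. Checking the eigenvectors of the current estimate is enough for PCA. In operator norm, an error of one sign is controlled by its diagonal blocks. Blocks of large dimension have small variance, so a suboptimal estimator is good enough for them.

### 1.1 Notation and organization of the paper

We write $\|\cdot\|$ and $\|\cdot\|_{\mathrm F}$ for the operator and Frobenius norms, $\|\cdot\|_2$ for the Euclidean norm, and $\preceq$ for the semidefinite order. The eigenvalues of a symmetric matrix $M$ are $\lambda_1(M)\ge\lambda_2(M)\ge\cdots$. We set $a\wedge b=\min(a,b)$ and $a_\pm=\max(\pm a,0)$. The letter $C$ denotes absolute constants that may change from line to line. Running times count arithmetic operations and symmetric eigendecompositions.

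Section 1.2 states the problem and reviews earlier work. Section 2 contains the main results, and Section 3 treats low-rank estimation. The proofs are in Section 4, with the technical lemmas proved in the supplement (Section 5).

### 1.2 Problem formulation and overview of the existing work

Let $X\in\mathbb R^d$ have unknown mean $\mu$ and covariance matrix $\Sigma\neq0$. Write $\lambda_j=\lambda_j(\Sigma)$ and $\mathbf r=\operatorname{tr}\Sigma/\|\Sigma\|$. Our only assumption is that, for a known $R\geq1$,
$$
\big(\mathbb E\langle X-\mu,v\rangle^4\big)^{1/2}\le R\,v^T\Sigma v\qquad\text{for all }v\in\mathbb R^d. \tag{1}
$$
For independent copies of $X$, the differences $(X_{2i}-X_{2i-1})/\sqrt2$ are centered, have covariance $\Sigma$, and satisfy (1) with $\sqrt2R$ in place of $R$. We therefore assume that we observe i.i.d. centered vectors $Z_1,\dots,Z_m$ satisfying (1).

Fix $\beta\ge1$. For Gaussian data and $m\ge\mathbf r+\beta$, the sample covariance matrix has operator-norm error of order at most
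$$
\|\Sigma\|\sqrt{\frac{\mathbf r+\beta}{m}} \tag{2}
$$
with probability $1-e^{-\beta}$ [12]. This is called the *sub-Gaussian rate*.

The truncation estimator of Minsker and Wei [14] is efficiently computable. Its error is of order $R\|\Sigma\|\sqrt{\mathbf r(\beta+\log d)/m}$, in which dimension and confidence multiply. Mendelson and Zhivotovskiy [13] attained (2) under (1) up to a logarithm. The logarithm is absent in Abdalla and Zhivotovskiy [1] and Oliveira and Rico [16]; see also Catoni and Giulini [3]. No polynomial-time implementation of these estimators is known.

Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni [4] asked whether (2) is attainable efficiently. For $\|\Sigma\|=1$ and $\beta=d$ they obtained error $d^{3/4}/\sqrt m$ up to logarithms, assuming that eighth moments have sum-of-squares certificates. They also gave evidence of a barrier for median-of-means methods. Recently, Hopkins and Tiegel [9] showed that bounded fourth moments can always be certified with a loss depending on the dimension. With a large polynomial sample size, this gives error $d^{1/4}\sqrt\eta$ when a fraction $\eta$ of the data is corrupted. Neither bound reaches (2) in high dimension.

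Efficient robust PCA was developed in [11, 7]. The closest result is that of Jambulapati, Kumar, Li, Pandey, Pensia and Tian [10], whose fast algorithm also tolerates contamination. Under (1) with $R$ constant, it captures a fraction $1-\gamma$ of the optimal variance from a sample of order $(d\log d+\beta)/\gamma^3$. A guarantee of this kind bounds the angle to the leading eigenvector only by a multiple of $\sqrt\gamma$. The results below need a sample of order $(d+\beta)/\gamma^2$, and for the leading eigenvector $\mathbf r$ replaces $d$ and the angle is of order $\gamma$.

We use several existing ideas:

- PAC-Bayesian control of truncated quadratic forms [3, 1, 16];
- the minimax construction of a stable subsample [17, 6];
- filtering [5], and the robustness of the lower tail [15, 11];
- contraction of the fourth-moment tensor with data points, which comes from [9] and underlies Lemma 2.1;
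- Talagrand's induction method [18].

## 2. Main results

We first describe a deletion procedure that makes the sample covariance accurate along any directions we can compute. We then choose the directions.

### 2.1 Pruning along computable directions

The procedure takes vectors $Z_1,\dots,Z_n$, an integer $k\ge1$, a number $\rho\ge0$ and a *rule* $\mathcal A$. A rule is any procedure that looks at the data and the current estimate and returns a finite list of nonzero vectors. Put
$$
K=1800,\qquad B=R\sqrt{n/k},\qquad \varepsilon(k)=32KR\sqrt{k/n}.
$$
No attempt is made to optimize constants. For $S\subseteq\{1,\dots,n\}$ define
$$
\widehat\Sigma(S)=\frac1n\sum_{i\in S}Z_iZ_i^T,\qquad 
W_v(S)=\frac1n\sum_{i\in S}\big(\langle Z_i,v\rangle^2\wedge B\big)Z_iZ_i^T. \tag{3}
$$

**Prune$(k,\rho,\mathcal A)$.** Start with $S=\{1,\dots,n\}$ and repeat the following steps.

1. Set $A=\widehat\Sigma(S)+\rho I$, and stop if $A$ is singular. Let $V$ consist of an orthonormal eigenbasis of $\widehat\Sigma(S)$ and the vectors returned by $\mathcal A$. Rescale them so that $v^TAv=1$.
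2. If $W_v(S)\preceq16KR^2A$ for all $v\in V$, output $\widehat\Sigma(S)$.
3. Otherwise take $v\in V$ and $u$ with $u^TAu=1$ and $u^TW_v(S)u>16KR^2$. Delete one index from $S$, drawn with fresh randomness and with probability proportional to $(\langle Z_i,v\rangle^2\wedge B)\langle Z_i,u\rangle^2$.

There are at most $n$ deletions, so the running time is polynomial whenever that of $\mathcal A$ is.

**Theorem 2.1.** *Let $Z_1,\dots,Z_n$ be i.i.d., centered, and satisfy (1). Suppose that $\Sigma+\rho I$ is invertible, that $\operatorname{tr}\big(\Sigma(\Sigma+\rho I)^{-1}\big)\le k$, and that $\varepsilon=\varepsilon(k)\le1/4$. For every rule $\mathcal A$, with probability at least $1-4e^{-k}$, the output $\widehat\Sigma$, the matrix $A=\widehat\Sigma+\rho I$ and the final list $V$ satisfy*
$$
A\succeq(1-\varepsilon)(\Sigma+\rho I), \tag{4}
$$
$$
\|A^{-1/2}(\widehat\Sigma-\Sigma)v\|_2\le\varepsilon\|A^{1/2}v\|_2\qquad\text{for all }v\in V. \tag{5}
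$$
*If $\rho\ge\|\Sigma\|$, then on the same event*
$$
\widehat\Sigma-\Sigma\succeq-3\varepsilon\rho I,\qquad \|(\widehat\Sigma-\Sigma)v\|_2\le3\varepsilon\rho\|v\|_2\quad\text{for all }v\in V. \tag{6}
$$

For $\rho=\|\Sigma\|$ and $k=\lceil\mathbf r+\beta\rceil$, the quantity $\varepsilon\rho$ is the sub-Gaussian rate. Thus, given any efficient method of searching for a bad direction, we can efficiently produce an estimate on which that method finds none.

### 2.2 Robust covariance estimation

We need one auxiliary estimator. It is suboptimal by a power of the dimension.

**Lemma 2.1.** *Let $Y_1,\dots,Y_n$ be i.i.d. copies of $Y\in\mathbb R^D$, where $\mathbb E\langle Y,v\rangle^4\le R^2\|v\|_2^4$ for all $v$. Let $k\ge5D^{3/4}\log(eD)$ be an integer. A randomized polynomial-time algorithm returns a symmetric matrix $\widetilde\Sigma$ such that, with probability at least $1-6e^{-k}$,*
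$$
\|\widetilde\Sigma-\mathbb EYY^T\|\le CRD^{1/4}\sqrt{k/n}.
$$

To define the final estimator, split the sample into three parts of size $n=\lfloor m/3\rfloor$.

**Step 1.** Divide the first part into $\lceil8\beta\rceil$ equal groups, discarding any remainder. Let $\hat t$ be $4/3$ times the median of the group means of $\|Z_i\|_2^2$. Let $k_*$ be the largest integer with $\varepsilon(k_*)\le1/4$, and put $\rho_*=\hat t/k_*$.

**Step 2.** Run Prune$(k_*,\rho_*,\emptyset)$ on the second part, and let $H=2(\text{output}+\rho_*I)$. For $a\geq0$:

- put $h_a=\lambda_{2^a}(H)$;
- let $Q_a$ project onto the eigenvectors of $H$ with indices at least $2^a$;
- put $P_a=Q_a-Q_{a+1}$.

Let $\ell$ be the first $a$ for which $2^a>d$ or $h_a\le16\rho_*$.

**Step 3.** Use the third part. Set $\widehat\Sigma_\ell=0$, and do the following for $a=\ell-1,\dots,0$.

- Apply Lemma 2.1 to the vectors $P_aZ_i/\sqrt{h_a}$, in the range of $P_a$, with $k_a'=\lceil5\cdot2^{3a/4}\log(e2^a)+\beta\rceil$. Let $\widetilde\Sigma_a$ be $h_a$ times the result.
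- Run Prune$(k_a,h_a,\mathcal A_a)$ on the vectors $Q_aZ_i$, in the range of $Q_a$, with $k_a=\lceil\hat t/h_a+\beta\rceil$. Call the output $\widehat\Sigma_a$.

Given a current estimate $M$, the rule $\mathcal A_a$ returns two vectors. The first is a top eigenvector of $P_aMP_a-\widetilde\Sigma_a$ in the range of $P_a$. The second, omitted if $Q_{a+1}=0$, is a top eigenvector of $Q_{a+1}MQ_{a+1}-\widehat\Sigma_{a+1}$ in the range of $Q_{a+1}$.

The output is $\widehat\Sigma_*=\widehat\Sigma_0$, together with the number $\hat\delta=3\varepsilon(k_0)h_0$. If some step is undefined, the output is zero. The procedure uses only the data, $R$ and $\beta$, and runs in time polynomial in $m$ and $d$. Let $(\hat\lambda_j,\hat v_j)$ be the eigenpairs of $\widehat\Sigma_*$ from the last round, in decreasing order and with $\|\hat v_j\|_2=1$. Define
$$
\Lambda(\Sigma)=\sum_{j=1}^d\frac{\log(ej)}{j^{3/4}}\,\lambda_j.
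$$

Our main result is the following.

**Theorem 2.2.** *Assume (1) and $m\ge CR^2(\mathbf r+\beta)$. With probability at least $1-Ce^{-\beta}$, we have*
$$
\hat\delta\le CR\|\Sigma\|\sqrt{\frac{\mathbf r+\beta}{m}},\qquad 
\widehat\Sigma_*\succeq\Sigma-\hat\delta I,\qquad 
\max_{j\le d}\|\Sigma\hat v_j-\hat\lambda_j\hat v_j\|_2\le\hat\delta, \tag{7}
$$
*and*
$$
\|\widehat\Sigma_*-\Sigma\|\le CR\left(\sqrt{\frac{\Lambda(\Sigma)\operatorname{tr}\Sigma}{m}}+\Lambda(\Sigma)\sqrt{\frac\beta m}\right). \tag{8}
$$

The right-hand side of (8) is the sub-Gaussian rate with $\Lambda(\Sigma)$ in place of $\|\Sigma\|$. We return to it in Section 2.4.

### 2.3 Principal component analysis

Let $\operatorname{Proj}_s$ and $\widehat{\operatorname{Proj}}_s$ project onto the top $s$ eigenvectors of $\Sigma$ and of the estimator. Assume that $\Delta_s=\lambda_s-\lambda_{s+1}>0$.

**Corollary 2.1.** *On the event of Theorem 2.2, for all such $s$,*
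$$
\max_{j\le s}\|(I-\operatorname{Proj}_s)\hat v_j\|_2\le\frac{2\hat\delta}{\Delta_s},\qquad 
\|\widehat{\operatorname{Proj}}_s-\operatorname{Proj}_s\|_{\mathrm F}\le CR\,\frac{\|\Sigma\|}{\Delta_s}\sqrt{\frac{s(\mathbf r+\beta)}{m}}.
$$

These are the bounds that the Davis–Kahan theorem gives for the exponential-time estimators of [1, 16]. They hold for every spectrum. When the leading eigenvalues are much larger than the rest, Theorem 2.1 gives more.

**Corollary 2.2.** *On the event of Theorem 2.1, the unit eigenvectors $\hat v_j$ of $\widehat\Sigma$ satisfy $\hat v_j^T\Sigma\hat v_j+\rho\ge(1-\varepsilon)^2(\lambda_j+\rho)$ for all $j$. If $(s+1)\varepsilon^2\le1/4$, then*
$$
\|\widehat{\operatorname{Proj}}_s-\operatorname{Proj}_s\|_{\mathrm F}\le12\sqrt{2s}\;\varepsilon\,\frac{\sqrt{(\lambda_s+\rho)(\lambda_{s+1}+\rho)}}{\Delta_s}.
$$

For invertible $\Sigma$, take $\rho=0$ and $k=\lceil d+\beta\rceil$. If $m\ge CR^2s(d+\beta)$, the error is then at most
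$$
CR\,\frac{\sqrt{\lambda_s\lambda_{s+1}}}{\Delta_s}\sqrt{\frac{s(d+\beta)}{m}}. \tag{9}
$$

**Remark 2.1.** For bounded $R$, neither term in (9) can be improved. For $s\le d/2$, the term in $d$ is the minimax rate in the Gaussian spiked model, as long as it is below the trivial bound $\sqrt s$ [2, 20]. The term in $\beta$ is forced by heavy tails, as we show in Section 4.4.

### 2.4 Bounds in terms of intrinsic dimension

The weights $j^{-3/4}\log(ej)$ belong to $\ell_q$ for every $q>4/3$. By Hölder's inequality, $\Lambda(\Sigma)\le C_p(\sum_j\lambda_j^p)^{1/p}$ for every $1\le p<4$, where $C_p$ depends only on $p$. Since also $\Lambda(\Sigma)\geq\|\Sigma\|$, we obtain the following.

**Corollary 2.3.** *Let $1\le p<4$, and suppose that $(\sum_j\lambda_j^p)^{1/p}\le L\|\Sigma\|$. On the event of Theorem 2.2,*
$$
\|\widehat\Sigma_*-\Sigma\|\le C\,C_pLR\,\|\Sigma\|\sqrt{\frac{\mathbf r+\beta}{m}}.
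$$

The condition holds with bounded $L$ if $\lambda_j\le C\lambda_1j^{-\alpha}$ for some fixed $\alpha>1/4$. It allows the effective rank to be as large as $d^{1-\alpha}$. For example, if $\lambda_j=j^{-1/3}$ and $\beta=\mathbf r\asymp d^{2/3}$, the error is of order $\sqrt{\mathbf r/m}$, against $\mathbf r/\sqrt m$ in [14]. Likewise, $\Lambda(\Sigma)$ is of order $\|\Sigma\|$ in a factor model with a bounded number of factors whose leading eigenvalue is at least $d^{1/4}\log d$ times the noise level.

**Remark 2.2.** For flat spectra, (8) falls short of (2). When $\Sigma=I$ and $\beta=d$, it gives the rate $d^{3/4}/\sqrt m$ of [4] up to a logarithm, under the weaker assumption (1). We do not claim that the exponent $1/4$ is optimal. The proof uses Lemma 2.1 only through its error bound, so any better estimator for flat blocks can be substituted.

## 3. Applications: low-rank covariance estimation

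Consider the soft-thresholded estimator
$$
\widehat\Sigma_*^{\,t}=\sum_j(\hat\lambda_j-t)_+\,\hat v_j\hat v_j^T.
$$
The usual analysis of such estimators, including the one in [14], starts from a bound on the operator-norm error. The weaker property (7) turns out to suffice.

**Theorem 3.1.** *On the event of Theorem 2.2, for every $t\ge4\hat\delta$,*
$$
\|\widehat\Sigma_*^{\,t}-\Sigma\|_{\mathrm F}^2\le26\min_{M\in\mathbb R^{d\times d}}\Big[\|M-\Sigma\|_{\mathrm F}^2+t^2\operatorname{rank}(M)\Big].
$$

With the data-driven choice $t=4\hat\delta$, each unit of rank costs at most $CR^2\|\Sigma\|^2(\mathbf r+\beta)/m$. The oracle inequality of [14] has leading constant one, but its cost involves $\mathbf r(\beta+\log d)$ in place of $\mathbf r+\beta$.

## 4. Proofs

### 4.1 Proof of Theorem 2.1

The probabilistic input is the following lemma, proved in Section 5.2.

**Lemma 4.1.** *Let $Y_1,\dots,Y_n$ be i.i.d. copies of $Y$, where $(\mathbb E\langle Y,v\rangle^4)^{1/2}\le R\,v^T\Gamma v$ for all $v$ and $0\preceq\Gamma\preceq I$. Let $k\ge\max(1,\operatorname{tr}\Gamma)$ and $B=R\sqrt{n/k}$. With probability at least $1-3e^{-k}$, there is a set $G$ with $|G^c|\le Kk$ such that, for all $\|v\|_2\le1$,*
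$$
\sum_{i=1}^n\big(\langle Y_i,v\rangle^2\wedge B\big)^2\le KkB^2, \tag{10}
$$
$$
\Big|\sum_{i=1}^n\langle Y_i,v\rangle^2\wedge B-n\mathbb E\langle Y,v\rangle^2\Big|\le KkB, \tag{11}
$$
$$
\sum_{i\in G}\big(\langle Y_i,v\rangle^2-B\big)_+\le KkB. \tag{12}
$$

We also need a deterministic inequality. For $T\subseteq S$, any $u,v$, and $W=W_v(S)$,
$$
|u^T\widehat\Sigma(T)v|\le\sqrt{|T|/n}\,\sqrt{u^TWu}+B^{-1}\sqrt{u^TWu\cdot v^TWv}. \tag{13}
$$
To see this, split $T$ according to whether $\langle Z_i,v\rangle^2\le B$. Then apply the Cauchy–Schwarz inequality to each part, noting that the weights in (3) equal $B$ on the second part.

Write $\Sigma_\rho=\Sigma+\rho I$ and $\tau=R\sqrt{k/n}$. Then $\tau=kB/n=R^2/B$ and $\varepsilon=32K\tau$. Apply Lemma 4.1 to $Y_i=\Sigma_\rho^{-1/2}Z_i$ with $\Gamma=\Sigma_\rho^{-1}\Sigma$, and fix a sample for which its conclusions hold. By (11) and (12),
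$$
\widehat\Sigma(S)\succeq\Sigma-\big(K+|S^c|/k\big)\tau\Sigma_\rho\quad\text{for every }S,\qquad 
\widehat\Sigma(G)\preceq\Sigma+2K\tau\Sigma_\rho. \tag{14}
$$

*Few points are deleted.* As long as $|S^c|\le4Kk$, (14) gives $A\succeq(1-5K\tau)\Sigma_\rho\succeq\Sigma_\rho/2$. Consider a deletion made at such a time, and put $x_i=\langle Z_i,v\rangle^2/2$ and $y_i=\langle Z_i,u\rangle^2/2$. Both sequences have the form $\langle Y_i,w\rangle^2$ with $\|w\|_2\le1$. By (10) and (12),
$$
\sum_{i\in G}(2x_i\wedge B)\,2y_i\le4\sum_{i=1}^n(x_i\wedge B)(y_i\wedge B)+4B\sum_{i\in G}(y_i-B)_+\le8KR^2n.
$$
The total score of $S$ exceeds $16KR^2n$. Hence, whatever happened earlier, the deleted index lies outside $G$ with conditional probability at least $1/2$. This can occur at most $Kk$ times. The probability of making $4Kk$ deletions is therefore at most
$$
\mathbb P\big(\mathrm{Bin}(4Kk,1/2)\le Kk\big)\le e^{-k}.
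$$

*The output is accurate.* Suppose that fewer deletions are made, and let $S$ be the final set. Then (4) follows from (14). Let $v\in V$ and $u^TAu=1$.

The complement of $S\cap G$ has at most $5Kk$ elements. By (14), the matrix $\widehat\Sigma(S\cap G)-\Sigma$ lies between $-12K\tau A$ and $12K\tau A$. The set $T=S\setminus G$ has at most $Kk$ elements, so (13) and the stopping rule give
$$
|u^T\widehat\Sigma(T)v|\le4K\tau+16K\tau.
$$
Adding the two bounds gives $|u^T(\widehat\Sigma-\Sigma)v|\le32K\tau$, which is (5).

Finally, (5) applied to the top eigenvector gives $(1-\varepsilon)\|A\|\le\|\Sigma\|+\rho$. If $\rho\ge\|\Sigma\|$, then $\|A\|\le3\rho$, and (6) follows from (4) and (5). $\square$

For later use, let $F=A^{-1/2}(\widehat\Sigma-\Sigma)A^{-1/2}$. By (4) and (5), for the unit eigenvectors $\hat v_j$ of $\widehat\Sigma$,
$$
0\preceq I-F=A^{-1/2}\Sigma_\rho A^{-1/2}\preceq\tfrac43I,\qquad\|F\hat v_j\|_2\le\varepsilon. \tag{15}
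$$

### 4.2 Proof of Theorem 2.2

*The trace.* By (1) and Minkowski's inequality, $\mathbb E\|Z_1\|_2^4\le R^2(\operatorname{tr}\Sigma)^2$. Each group in Step 1 has at least $64R^2$ elements. By Chebyshev's inequality, its mean is within $\operatorname{tr}\Sigma/4$ of $\operatorname{tr}\Sigma$ with probability at least $3/4$. Hoeffding's inequality then gives $\operatorname{tr}\Sigma\le\hat t\le2\operatorname{tr}\Sigma$ with probability at least $1-e^{-\beta}$.

We condition on a first part for which this holds. The assumption on $m$ ensures that $k_*\ge\max(40\mathbf r,\,2\beta+2)$. Hence $\rho_*\le\|\Sigma\|/20$ and $\rho_*\le CR^2\operatorname{tr}\Sigma/m$.

*The blocks.* Theorem 2.1 applies in Step 2 because $\operatorname{tr}\Sigma/\rho_*\le k_*$. On its event, we claim that
$$
\Sigma\preceq H,\qquad\lambda_j(H)\le4(\lambda_{\lceil j/2\rceil}+\rho_*)\quad\text{for all }j. \tag{16}
$$
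The first claim follows from (4). For the second, compress $F$ to the span of the top $j$ eigenvectors of $A=H/2$. By (15), the compression has squared Frobenius norm at most $j/16$, so at most $j/4$ of its eigenvalues exceed $1/2$. The span is invariant under $A^{1/2}$. It therefore contains a subspace of dimension at least $j/2$ on which
$$
x^T(\Sigma+\rho_*I)x\ge\tfrac12x^TAx\ge\tfrac14\lambda_j(H)\|x\|_2^2.
$$
The Courant–Fischer formula now gives (16).

We condition also on a Step 2 for which (16) holds. Since $h_0\ge\|\Sigma\|>16\rho_*$, we have $\ell\ge1$. For $a<\ell$, (16) and $h_a>16\rho_*$ give
$$
\|Q_a\Sigma Q_a\|\le h_a\le6\lambda_{\lceil2^{a-1}\rceil}.
$$
In particular, $2^ah_a\le12\operatorname{tr}\Sigma$. For $a\geq2$, compare $h_a$ with the eigenvalues whose indices lie in $(2^{a-2},2^{a-1}]$. Summing over $a$ yields
$$
\sum_{a<\ell}2^ah_a\le C\operatorname{tr}\Sigma,\qquad\sum_{a<\ell}(a+1)2^{a/4}h_a\le C\Lambda(\Sigma). \tag{17}
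$$

*The events in Step 3.* We have $\operatorname{tr}\Sigma/h_a\le k_a\le k_*$, so Theorem 2.1 applies at each level, in the form (6). The rule $\mathcal A_a$ depends on the same data, which that theorem allows. Lemma 2.1 also applies, since $\operatorname{rank}P_a\le2^a$. Moreover, $k_a\ge\beta+2^a/12$ and $k_a'\ge\beta+a$. All these conclusions therefore hold together with probability at least $1-Ce^{-\beta}$.

Put $E_a=\widehat\Sigma_a-Q_a\Sigma Q_a$, $\delta_a=3\varepsilon(k_a)h_a$ and $\eta_a=\|\widetilde\Sigma_a-P_a\Sigma P_a\|$. Then $E_a\succeq-\delta_aQ_a$, and
$$
\delta_a\le\frac{CR}{\sqrt m}\Big(\sqrt{h_a\operatorname{tr}\Sigma}+h_a\sqrt\beta\Big),\qquad 
\eta_a\le\frac{CRh_a}{\sqrt m}\Big(2^{5a/8}\sqrt{a+1}+2^{a/4}\sqrt\beta\Big). \tag{18}
$$
Since $Q_0=I$ and $\|\Sigma\|\le h_0\le6\|\Sigma\|$, the case $a=0$ proves (7).

*Assembling the blocks.* Set $\delta_\ell=16\rho_*$ and $E_\ell=-Q_\ell\Sigma Q_\ell$, so that $-\delta_\ell Q_\ell\preceq E_\ell\preceq0$. Let $x_a=\lambda_1(E_a)_+$, and note that $x_\ell=0$.

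Fix $a<\ell$, and let $z$ be the second vector returned by $\mathcal A_a$ in the final round, normalized to unit length. By (6), $z^TE_az\le\delta_a$. For every unit vector $y$ in the range of $Q_{a+1}$,
$$
\begin{aligned}
y^TE_ay&=y^T(\widehat\Sigma_a-\widehat\Sigma_{a+1})y+y^TE_{a+1}y\\
&\le z^T(\widehat\Sigma_a-\widehat\Sigma_{a+1})z+x_{a+1}\\
&=z^TE_az-z^TE_{a+1}z+x_{a+1}\;\le\;\delta_a+\delta_{a+1}+x_{a+1}.
\end{aligned}
$$
The same argument with the first vector gives $y^TE_ay\le\delta_a+2\eta_a$ for unit $y$ in the range of $P_a$.

The matrix $N=E_a+\delta_aQ_a$ is nonnegative definite. Consequently,
$$
\|N\|=\|N^{1/2}(P_a+Q_{a+1})N^{1/2}\|\le\|P_aNP_a\|+\|Q_{a+1}NQ_{a+1}\|.
$$
It follows that
$$
x_a\le x_{a+1}+3\delta_a+\delta_{a+1}+2\eta_a.
$$
The coefficient of $x_{a+1}$ is one, so the errors of the different levels only add. Since $\|E_0\|\le\max(x_0,\delta_0)$, we obtain
$$
\|\widehat\Sigma_*-\Sigma\|\le\sum_{a<\ell}(4\delta_a+2\eta_a)+16\rho_*.
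$$

By (17) and the Cauchy–Schwarz inequality,
$$
\sum_{a<\ell}\sqrt{h_a}\le C\sqrt{\Lambda(\Sigma)},\qquad 
\sum_{a<\ell}2^{5a/8}\sqrt{a+1}\,h_a=\sum_{a<\ell}\sqrt{2^ah_a}\sqrt{(a+1)2^{a/4}h_a}\le C\sqrt{\Lambda(\Sigma)\operatorname{tr}\Sigma}.
$$
The terms in (18) that contain $\sqrt\beta$ are summed directly by (17). Finally, $\rho_*\le CR\sqrt{\|\Sigma\|\operatorname{tr}\Sigma/m}$ because $m\ge R^2\mathbf r$. This proves (8). $\square$

### 4.3 Proofs of Corollaries 2.1 and 2.2

Write $Q=I-\operatorname{Proj}_s$. We use the identity
$$
\|\widehat{\operatorname{Proj}}_s-\operatorname{Proj}_s\|_{\mathrm F}^2=2\sum_{j\le s}\|Q\hat v_j\|_2^2.
$$

*Corollary 2.1.* There is nothing to prove unless $\Delta_s\ge2\hat\delta$. In that case (7) gives $\hat\lambda_j\ge\lambda_s-\hat\delta\ge\lambda_{s+1}+\Delta_s/2$ for $j\le s$. Since $Q$ commutes with $\Sigma$,
$$
\tfrac12\Delta_s\|Q\hat v_j\|_2\le\|Q(\hat\lambda_jI-\Sigma)\hat v_j\|_2\le\hat\delta.\qquad\square
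$$

*Corollary 2.2.* Let $a_j=\lambda_j(A)$ and $b_j=\lambda_j+\rho$. By (4), $a_j\ge(1-\varepsilon)b_j$. By (15), $\hat v_j^T\Sigma_\rho\hat v_j\ge(1-\varepsilon)a_j$. This proves the first claim.

For the second, (15) gives $\|F\,\widehat{\operatorname{Proj}}_{s+1}\|\le\varepsilon\sqrt{s+1}\le1/2$. The Courant–Fischer formula then yields $a_{s+1}\le2b_{s+1}$.

Let $u$ be a unit vector in the range of $Q$, and let $y=A^{1/2}u$. By (15),
$$
\|(I-F)y\|_2^2\le\tfrac43u^T\Sigma_\rho u\le\tfrac43b_{s+1}.
$$
Therefore
$$
\|y\|_2\le\|(I-F)y\|_2+\|\widehat{\operatorname{Proj}}_sFy\|_2+\|(I-\widehat{\operatorname{Proj}}_s)y\|_2\le\sqrt{\tfrac43b_{s+1}}+\tfrac12\|y\|_2+\sqrt{2b_{s+1}}.
$$
Hence $\|QA^{1/2}\|\le6\sqrt{b_{s+1}}$. Since $(a_jI-\Sigma_\rho)\hat v_j=\sqrt{a_j}\,A^{1/2}F\hat v_j$, we get
$$
(a_j-b_{s+1})\|Q\hat v_j\|_2\le6\varepsilon\sqrt{a_jb_{s+1}}.
$$

Suppose that $\Delta_s\ge2\varepsilon b_s$. For $j\le s$ we have $a_j\ge(1-\varepsilon)b_s\ge b_{s+1}+\Delta_s/2$. The function $x\mapsto\sqrt x/(x-b_{s+1})$ decreases for $x>b_{s+1}$, so
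$$
\|Q\hat v_j\|_2\le12\varepsilon\sqrt{b_sb_{s+1}}/\Delta_s.
$$
If instead $\Delta_s<2\varepsilon b_s$, then $b_{s+1}\ge b_s/2$ and the right-hand side exceeds one. $\square$

### 4.4 The lower bound in Remark 2.1

Let $d=2s$, $\theta>1$ and $p=\beta/(2m)\le1/2$. With probability $1-p$, let $(U,U')$ be standard Gaussian in $\mathbb R^{2s}$. With probability $p$, let $(U,U')=p^{-1/4}(g,\pm g)$, where $g$ is standard Gaussian in $\mathbb R^s$. The two signs define two laws of $Z=(\sqrt\theta\,U,U')$.

Unit marginals of $(U,U')$ have fourth moment at most $15$ and variance at least $1/2$, so (1) holds with $R=8$. The two covariance matrices are
$$
\begin{pmatrix}c\theta&\pm\sqrt{\theta p}\\ \pm\sqrt{\theta p}&c\end{pmatrix}\otimes I_s,\qquad c=1-p+\sqrt p.
$$
They have the same eigenvalues, with $\lambda_s\lambda_{s+1}\le2\theta$. Their projectors $\operatorname{Proj}_s$ are at Frobenius distance $2\sqrt{2s\theta p}/\Delta_s$.

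The two laws of the sample have common mass at least $(1-p)^m\ge e^{-\beta}$. Hence, under one of them, any estimator has error at least
$$
\frac{\sqrt{\lambda_s\lambda_{s+1}}}{\Delta_s}\sqrt{\frac{s\beta}{2m}}
$$
with probability at least $e^{-\beta}/2$. $\square$

### 4.5 Proof of Theorem 3.1

By the Eckart–Young theorem, the minimum in the statement equals $\Phi=\sum_j(\lambda_j\wedge t)^2$. Let $P$ project onto the $\hat v_j$ with $\hat\lambda_j>t$, and let $s$ be its rank. For these $j$, (7) gives $\|(\widehat\Sigma_*^{\,t}-\Sigma)\hat v_j\|_2\le5t/4$. Hence
$$
\|\widehat\Sigma_*^{\,t}-\Sigma\|_{\mathrm F}^2\le4st^2+\|(I-P)\Sigma(I-P)\|_{\mathrm F}^2.
$$
The $j$th eigenvalue of $(I-P)\Sigma(I-P)$ is at most $\lambda_j$ by interlacing, and at most $t+\hat\delta\le2t$ by (7). The last term is therefore at most $4\Phi$.

Next, $\|P(\widehat\Sigma_*-\Sigma)P\|_{\mathrm F}^2\le st^2/16$, so at most $s/4$ eigenvalues of this matrix exceed $t/2$. Thus $\Sigma$ has at least $3s/4$ eigenvalues of size at least $t/2$, and $st^2\le16\Phi/3$. The total is at most $26\Phi$. $\square$

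## 5. Supplement

### 5.1 Preliminaries

We use three standard inequalities.

**PAC-Bayesian inequality** (see [3]). Let $Y_1,\dots,Y_n$ be i.i.d. copies of $Y$, let $f(y,\vartheta)$ be bounded and measurable, and let $\pi$ be a fixed law for $\vartheta$. With probability at least $1-e^{-k}$, for all laws $\nu$,
$$
\sum_{i=1}^n\mathbb E_\nu f(Y_i,\vartheta)\le n\,\mathbb E_\nu\log\mathbb E_Ye^{f(Y,\vartheta)}+\mathrm{KL}(\nu\|\pi)+k.
$$

**Matrix Chernoff inequality** [19]. Let $M_i$ be independent $D\times D$ matrices with $0\preceq M_i\preceq bI$ and $\|\sum\mathbb EM_i\|\le\mu$. For $t\ge2e\mu$,
$$
\mathbb P\Big(\Big\|\sum M_i\Big\|\ge t\Big)\le D\,2^{-t/b}.
$$

**Matrix Bernstein inequality** [19]. Let $M_i$ be independent, centered, symmetric $D\times D$ matrices with $\|M_i\|\le b$ and $\|\sum\mathbb EM_i^2\|\le\sigma^2$. With probability at least $0.9$,
$$
\Big\|\sum M_i\Big\|\le C\Big(\sigma\sqrt{\log(eD)}+b\log(eD)\Big).
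$$

### 5.2 Proof of Lemma 4.1

Let $\mathcal M=\{M\succeq0:\operatorname{tr}M\le1\}$. For $M\in\mathcal M$, write $q(y)=y^TMy$ and $q_i=q(Y_i)$. We first show that, with probability at least $1-3e^{-k}$, for all $M\in\mathcal M$,
$$
\sum_i(q_i\wedge B)^2\le300kB^2,\qquad\Big|\sum_iq_i\wedge B-n\mathbb Eq(Y)\Big|\le300kB. \tag{19}
$$
The choice $M=vv^T$ then gives (10) and (11).

Let $\pi$ be the law of a pair $(\xi,\xi')$ of independent $N(0,I/k)$ vectors. Let $\nu$ be the law of $\vartheta=(\theta,\theta')=(g+\xi,g+\xi')$, where $g\sim N(0,M)$ is independent of $(\xi,\xi')$. By convexity, $\mathrm{KL}(\nu\|\pi)\le k\,\mathbb E\|g\|_2^2\le k$.

Under $\nu$, both $\langle y,\theta\rangle$ and $\langle y,\theta'\rangle$ are centered Gaussian with variance $s(y)=y^T(M+I/k)y$. Diagonalizing $M+I/k$ and applying Minkowski's inequality gives
$$
\big(\mathbb Es(Y)^2\big)^{1/2}\le R\operatorname{tr}\big((M+I/k)\Gamma\big)\le2R.
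$$
Hence $n\,\mathbb Es(Y)^2/B^2\le4k$.

First apply the PAC-Bayesian inequality to $f=(\langle y,\theta\rangle^4/B^2)\wedge1$. Since $e^f\le1+2f$, we get $\sum_i\mathbb E_\nu f(Y_i,\vartheta)\le26k$. A standard Gaussian variable exceeds one in absolute value with probability above $0.3$, so
$$
\sum_i\big(s(Y_i)^2/B^2\big)\wedge1\le90k. \tag{20}
$$
Since $q\le s$, this proves the first part of (19).

Next let $a(y)=\langle y,\theta\rangle\langle y,\theta'\rangle/B$ and $\psi(x)=(|x|\wedge1)\operatorname{sign}x$. Then
$$
\mathbb E_\nu a(y)=q(y)/B,\qquad\mathbb E_\nu a(y)^2\le3s(y)^2/B^2.
$$
We have $|\psi(x)-x|\le x^2$ and $e^{\pm\psi(x)}\le1\pm x+2x^2$. The PAC-Bayesian inequality for $f=\pm\psi(a)$ therefore gives
$$
\Big|\sum_i\mathbb E_\nu\psi(a(Y_i))-n\mathbb Eq(Y)/B\Big|\le26k.
$$
Treating the cases $s(y)\le B$ and $s(y)>B$ separately, we find
$$
\big|\mathbb E_\nu\psi(a(y))-(q(y)/B)\wedge1\big|\le3\big((s(y)^2/B^2)\wedge1\big).
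$$
Together with (20), this proves the second part of (19).

It remains to construct $G$. Let
$$
\mathcal W=\Big\{w\in[0,1]^n:\sum_i(1-w_i)\le300k\Big\}.
$$
For each $M\in\mathcal M$, (19) shows that the weights $w_i=\mathbf 1\{q_i\le B\}$ lie in $\mathcal W$ and satisfy
$$
\sum_iw_iq_i-n\mathbb Eq(Y)\le300kB.
$$
The left-hand side is affine in $w$ and in $M$, and both $\mathcal W$ and $\mathcal M$ are convex and compact. By the minimax theorem, a single $w\in\mathcal W$ satisfies this inequality for all $M$. For that $w$,
$$
\sum_iw_i(q_i-B)_+=\sum_iw_iq_i-\sum_iq_i\wedge B+\sum_i(1-w_i)(q_i\wedge B)\le900kB.
$$
The set $G=\{i:w_i\ge1/2\}$ has $|G^c|\le600k$ and satisfies (12). $\square$

### 5.3 A deletion lemma

The next lemma turns constant probability into exponentially high probability at the price of a few deletions. It is a variant of Talagrand's inequality for control by several points [18], and we prove it by his induction. Its advantage here is that it applies to properties involving pairs of observations.

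**Lemma 5.1.** *Let $\mathcal D$ be a measurable family of finite sequences that contains the empty sequence and is closed under taking subsequences. Let $f(y_1,\dots,y_n)$ be the least number of terms whose deletion leaves a sequence in $\mathcal D$. For i.i.d. $Y_i$,*
$$
\mathbb E\,2^{f(Y_1,\dots,Y_n)}\cdot\mathbb P\big((Y_1,\dots,Y_{2n})\in\mathcal D\big)\le1.
$$

*Proof.* It suffices to treat laws on a finite set $\Omega$. Indeed, we may apply that case to the empirical law of $N$ independent copies of $Y_1$. As $N\to\infty$, both factors converge in probability, since they are V-statistics with bounded kernels.

View a sequence of length $2n$ as a sequence of $n$ pairs. For $\mathcal E\subseteq(\Omega^2)^n$, let
$$
d_{\mathcal E}(y)=\min_{z\in\mathcal E}\#\{i:y_i\text{ is not an entry of the pair }z_i\}.
$$
If $\mathcal E$ consists of the sequences of length $2n$ in $\mathcal D$, then $f\le d_{\mathcal E}$. We show by induction on $n$ that $\mathbb E2^{d_{\mathcal E}}\le1/\mathbb P(\mathcal E)$. The case $n=0$ is trivial, and we may assume that $\mathbb P(\mathcal E)>0$.

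Let $\mathcal E_z$ be the section of $\mathcal E$ in which the last pair equals $z$. Put
$$
p=\max_z\mathbb P(\mathcal E_z),\qquad h(\omega)=\max_{z\ni\omega}\mathbb P(\mathcal E_z)/p,\qquad g=\min(1/h,2)\in[1,2].
$$
Given $Y_n=\omega$, we may use a section with $z\ni\omega$ at no cost, or the largest section at a cost of one. The induction hypothesis thus gives $\mathbb E2^{d_{\mathcal E}}\le\mathbb Eg/p$.

On the other hand, $\mathbb P(\mathcal E_{(\omega,\omega')})\le p\min(h(\omega),h(\omega'))$. Hence $\mathbb P(\mathcal E)\le p\,\mathbb E[1/\max(g,g')]$, where $g'$ is an independent copy of $g$. It remains to prove that
$$
\mathbb Eg\cdot\mathbb E[1/\max(g,g')]\le1.
$$

Let $\bar g=\mathbb Eg$, $\zeta=\max(g,g')-\bar g$, $q=\mathbb P(g<\bar g)$ and $e_0=\mathbb E(g-\bar g)_+=\mathbb E(g-\bar g)_-$. Pointwise,
$$
\zeta_+\ge(g-\bar g)_++(g'-\bar g)_+\mathbf 1\{g<\bar g\},\qquad\zeta_-\le(g-\bar g)_-\mathbf 1\{g'<\bar g\}.
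$$
Since $\max(g,g')\in[1,2]$,
$$
1-\bar g\,\mathbb E\frac1{\max(g,g')}=\mathbb E\frac{\zeta}{\max(g,g')}\ge\frac{\mathbb E\zeta_+}2-\mathbb E\zeta_-\ge\Big(\frac{1+q}2-q\Big)e_0\ge0.\qquad\square
$$

### 5.4 Proof of Lemma 2.1

Put
$$
B=R\sqrt{n/k},\qquad\tau=R\sqrt{k/n},\qquad\alpha=D^{1/4}\tau,\qquad L=D^{3/4}B.
$$
By the Cauchy–Schwarz inequality, $\|\mathbb E\|Y\|_2^2YY^T\|\le R^2D$ and $\mathbb E\|Y\|_2^4\le R^2D^2$.

The algorithm first replaces by zero every observation with $\|Y_i\|_2^2>L$. This preserves the moment assumption and changes $\mathbb EYY^T$ by at most $R^2D/L=\alpha$ in operator norm. We may therefore assume that $\|Y\|_2^2\le L$.

Define $\widehat\Sigma(S)$ and $W_v(S)$ by (3), with $Y_i$ in place of $Z_i$, and let
$$
N(S)=\frac1n\sum_{i\in S}\|Y_i\|_2^2\,Y_iY_i^T.
$$
Call an index $j$ *long* if $\|Y_j\|_2^2>B$, and in that case write $\bar Y_j=Y_j/\|Y_j\|_2$.

**The algorithm.** Start with $S=\{1,\dots,n\}$. As long as one of the following rounds is possible, perform one.

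- If $u^TN(S)u>24R^2D$ for a unit vector $u$, delete an index of $S$ drawn with probability proportional to $\|Y_i\|_2^2\langle Y_i,u\rangle^2$.
- If $u^TW_{\bar Y_j}(S)u>24R^2$ for a unit vector $u$ and a long $j\in S$, draw an index of $S$ with probability proportional to $(\langle Y_i,\bar Y_j\rangle^2\wedge B)\langle Y_i,u\rangle^2$. Delete both this index and $j$.

When neither round is possible, output $\widehat\Sigma(S)$.

**A good subset.** Let $k'=k\sqrt D$ and $B'=R\sqrt{n/k'}$. Then $k'\geq\max(D,5)$ and $k'B'=n\alpha$. Let $\mathcal D$ be the family of sequences, indexed by a set $G$, that satisfy the following conditions:

- **(a)** $\|N(G)\|\le12R^2D$;
- **(b)** $\|W_{\bar Y_j}(G)\|\le12R^2$ for every long $j\in G$;
- **(c)** $\sum_{i\in G}(\langle Y_i,v\rangle^2-B')_+\le C_1n\alpha$ for all unit $v$.

Here $C_1$ is an absolute constant, and the normalization $1/n$ in (a) and (b) is kept fixed. The family $\mathcal D$ is closed under taking subsequences. We claim that, for $C_1$ large enough, a sample of size $2n$ belongs to $\mathcal D$ with probability at least $1/2$.

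Let $x=k/D^{3/4}\ge5\log(eD)$. The summands in (a) have norm at most $L^2/n\le R^2D/x$, and the mean of their sum has norm at most $2R^2D$. By the matrix Chernoff inequality, (a) fails with probability at most $D2^{-11x}$.

For (b), condition on $Y_j$. Every summand, including the one with $i=j$, has norm at most $BL/n=R^2/x\le R^2$. The sum of the others has conditional mean of norm at most $2R^2$. So (b) fails at $j$ with conditional probability at most $D2^{-11x}$. Each index is long with probability at most $R^2D^2/B^2=kD^2/n$. Altogether, (a) or (b) fails with probability at most
$$
(1+2kD^2)\,D\,2^{-11x}\le3xD^42^{-11x}<0.1.
$$

For (c), the matrix Bernstein inequality gives, with probability at least $0.9$,
$$
\Big\|\sum_{i\le2n}(Y_iY_i^T-\mathbb EYY^T)\Big\|\le C\Big(R\sqrt{nD\log(eD)}+L\log(eD)\Big)\le Cn\alpha.
$$
Apply (11), with $\Gamma=I$ and with $k'$ in place of $k$, to each half of the sample. This fails with probability at most $6e^{-5}$. Subtracting the resulting bounds from the last display gives (c), because $(t-B')_+=t-t\wedge B'$. The claim is proved.

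We return to the actual sample of size $n$. By Lemma 5.1 and Markov's inequality, with probability at least $1-2e^{-k}$ there is a set $G$ with $|G^c|\le2k$ that satisfies (a)–(c). With probability at least $1-3e^{-k}$, (11) also holds for this sample with $k'$ and $B'$. Fix a sample with both properties.

**Few points are deleted.** Every round deletes an index outside $G$ with conditional probability at least $1/2$. For a round of the first kind, this follows from (a). For a round of the second kind, it is certain if $j\notin G$, and it follows from (b) if $j\in G$. Since
$$
\mathbb P\big(\mathrm{Bin}(8k,1/2)\le2k\big)\le e^{-k},
$$
the final set $S$ satisfies $|S^c|\le16k$ except with probability $e^{-k}$.

**The output is accurate.** The complement of $S\cap G$ has at most $18k\le18k'$ elements. By (11) and (c),
$$
\|\widehat\Sigma(S\cap G)-\mathbb EYY^T\|\le C\alpha.
$$
The indices in $S\setminus G$ that are not long contribute at most $2kB/n=2\tau$ in operator norm.

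Let $T$ be the set of long indices in $S\setminus G$, and let $M=\widehat\Sigma(T)$. By (13) and the stopping rule,
$$
\|M\bar Y_j\|_2\le C\tau\qquad\text{for all }j\in T.
$$
Let $z$ be a top unit eigenvector of $M$, and put $\gamma=\frac1n\sum_{j\in T}\langle\bar Y_j,z\rangle^2$. Since $Mz=\|M\|z$ and $|T|\le2k$,
$$
\|M\|^2\gamma=\frac1n\sum_{j\in T}\langle M\bar Y_j,z\rangle^2\le C\tau^2\,\frac kn.
$$
By the Cauchy–Schwarz inequality and the stopping rule,
$$
\|M\|^2=\Big(\frac1n\sum_{j\in T}\|Y_j\|_2\langle Y_j,z\rangle\langle\bar Y_j,z\rangle\Big)^2\le z^TN(S)z\cdot\gamma\le24R^2D\gamma.
$$
Combining the last two displays gives $\|M\|^4\le CR^2D\tau^2k/n=C\alpha^4$. Hence the output is within $C\alpha=CRD^{1/4}\sqrt{k/n}$ of $\mathbb EYY^T$, with probability at least $1-6e^{-k}$. $\square$
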